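\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.05in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\les}{\lessapprox}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
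\DeclareMathOperator{\im}{Im}

\begin{document}
\title[Two-dimensional quantum Euler--Poisson equations]{Global smooth solutions of two-dimensional quantum Euler--Poisson equations with vorticity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 35Q35, 76Y05, 35Q55}
\keywords{quantum hydrodynamics, Euler--Poisson equations, vorticity, global regularity, a dispersive-transport system.}

\begin{abstract}
We prove that the two-dimensional quantum Euler--Poisson equations have a global smooth solution for all smooth data of small energy with integrable vorticity. The flow may be rotational, and no symmetry, damping or weighted bound is assumed. The main step is a H\"older estimate for the density which is uniform in time and uses only the energy and the $L^1\cap L^\infty$ norm of the vorticity along the evolution.
\end{abstract}

\maketitle

\section{Introduction}
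\subsection{Overview}
A collisionless gas of electrons in a uniform background of ions is described, when quantum diffraction is retained, by the quantum Euler--Poisson equations \cite{Haas}. On $\R\times\R^2$ they read
\begin{equation}\label{QEP}
\begin{cases}
\partial_t\rho+\dv(\rho u)=0,\\
\partial_tu+u\cdot\nabla u+\nabla h(\rho)+\nabla\Phi=\dfrac12\nabla\dfrac{\Delta\sqrt\rho}{\sqrt\rho},\\
-\Delta\Phi=\rho-1,
\end{cases}
\qquad (\rho,u)|_{t=0}=(\rho_0,u_0).
\end{equation}
Here $\rho$, $u$ and $\Phi$ are the density, the velocity and the electric potential. The enthalpy $h$ is smooth on $(0,\infty)$, and
\begin{equation}\label{sound}
h(1)=0,\qquad c^2:=h'(1)>0.
\end{equation}
The other physical constants have been removed by scaling.

For inviscid plasma models, dispersion keeps small \emph{irrotational} perturbations of the rest state smooth for all time. Vorticity does not disperse, and whether small \emph{rotational} perturbations stay smooth is a basic open question for these models. We answer it for \eqref{QEP}.

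\subsection{Background}
Without the quantum term, \eqref{QEP} is the Euler--Poisson system for electrons. Guo \cite{Guo} constructed global small irrotational solutions in three dimensions. The planar irrotational problem was solved by Ionescu--Pausader \cite{IP} and Li--Wu \cite{LW}. For the three-dimensional Euler--Maxwell system with vorticity, Ionescu--Lie \cite{IL} obtained a lifespan inversely proportional to the size of the vorticity. They left global existence with vorticity open, for the Euler--Poisson systems as well.

Without the electric field, \eqref{QEP} is a case of the Euler--Korteweg system. Its local theory is due to Benzoni-Gavage--Danchin--Descombes \cite{BDD}. Audiard--Haspot \cite{AH} proved global existence for small irrotational data in dimensions $d\ge3$; recent irrotational lifespan bounds for $d\geq 2$ are in \cite{KTY}. For rotational data, Audiard \cite{Aud} ($d\ge3$) and Sun \cite{Sun} ($d=3$) again reached the inverse of the size of the rotational part. Audiard also showed that a smooth quantum fluid can break down by forming a vacuum.

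For the quantum system with an electric field, Antonelli--Marcati \cite{AM1,AM2} constructed global weak solutions of finite energy. These come from a wave function, and so they are irrotational away from the vacuum. Quantized point vortices are included in \cite{AMZ}. With a damping term, global solutions of positive density are known; see Li--Marcati \cite{LM} and Zheng \cite{Zheng}. To our knowledge, for none of the undamped systems above has global regularity near the rest state been proved for general rotational data.

\subsection{Motivation}
The lifespan bounds in \cite{IL,Aud,Sun} propagate the smallness of a high Sobolev norm. This cannot be expected to last, because the gradient of the vorticity may grow. In the incompressible planar theory of Yudovich \cite{Yud} the growth is harmless, since the continuation of the solution is governed by conserved quantities. We look for an argument of the same kind.

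For \eqref{QEP} it turns out to be enough to keep $\rho$ close to $1$. The energy controls $\rho-1$ in $H^1(\R^2)$, which just fails to embed in $L^\infty$. One may try to recover the loss from dispersion. The energy bounds the nonlinearity in $L^1_x$, and in three or more dimensions this makes the Duhamel integral converge in $L^\infty_x$, as in Tao \cite{Tao}. In the plane the decay rate is $t^{-1}$, and the integral diverges logarithmically. The nonlinearity does not decay, since vortices persist. Our task is to gain a power of $t$ nevertheless.

\subsection{Statement of the result}
\subsubsection{Some definitions}
\begin{definition}
A solution of \eqref{QEP} on a time interval $I$ is \emph{smooth} if $\rho>0$ and $(\rho-1,u,\nabla\Phi)\in C(I;H^m)$ for every $m$. Smooth data are defined in the same way.
\end{definition}

\begin{definition}
We write $n=\rho-1$, $\omega=\curl u$ and $D_t=\partial_t+u\cdot\nabla$. The specific vorticity and the energy are
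\[
\varpi=\frac{\omega}{\rho},\qquad
\mathbf E=\int_{\R^2}\Big(\frac12\rho|u|^2+\frac12|\nabla\sqrt\rho|^2+\int_1^\rho h(s)\,ds+\frac12|\nabla\Phi|^2\Big)dx .
\]
\end{definition}
For smooth solutions $\mathbf E$ is conserved, and
\begin{equation}\label{vort}
\partial_t\omega+\dv(\omega u)=0,\qquad D_t\varpi=0.
\end{equation}
Hence $\|\omega\|_{L^1}$ and $\|\varpi\|_{L^\infty}$ are conserved too.

\subsubsection{The main theorem}
\begin{theorem}\label{main}
Assume \eqref{sound}. There is $\alpha>0$ such that for every $M\ge1$ there are $\epsilon_*,C>0$ with the following property. Let $(\rho_0,u_0)$ be smooth data with
\begin{gather}
\|\rho_0-1\|_{H^2}+\|u_0\|_{H^1}+\|\omega_0\|_{L^1\cap L^\infty}\le M,\label{dataM}\\
\|\rho_0-1\|_{H^1}+\|u_0\|_{L^2}+\|\nabla\Phi_0\|_{L^2}\le\epsilon\le\epsilon_* .\label{dataE}
\end{gather}
Then \eqref{QEP} has a unique smooth solution on $\R\times\R^2$, and
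\begin{equation}\label{concl}
\sup_{t\in\R}\|\rho(t)-1\|_{L^\infty}\le C\epsilon^{1/2},\qquad \sup_{t\in\R}\|\rho(t)\|_{C^\alpha}\le C .
\end{equation}
\end{theorem}

\begin{remark}
The theorem applies to $\rho_0=1$ and $u_0=\epsilon U$, for any Schwartz vector field $U$ and small $\epsilon$. Since $M$ is arbitrary, the vorticity need not be small.
\end{remark}

\begin{remark}
We do not claim decay, or uniform bounds in higher Sobolev norms. The electric field is essential for the proof, since it gives the linear waves a spectral gap. We make no claim about the system without it.
\end{remark}

\subsection{A sketch of the proof}
A gauge transformation turns \eqref{QEP} into the transport equation \eqref{vort}, coupled to a semilinear equation
\[
(\partial_t+i\Lambda)Z=\text{quadratic terms}+\cdots,\qquad \Lambda(\xi)=\big(1+c^2|\xi|^2+\tfrac14|\xi|^4\big)^{1/2}.
\]
To bound the part of $Z$ at frequency $N$ at a given point, we test the equation against a wave $\phi$ issued from that point. At time distance $T$ it has size $T^{-1}$. Each dyadic time interval therefore contributes $O(1)$, and we must improve this to $O(T^{-\alpha})$. We ignore powers of $N$ in this sketch.

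The first point is that $\phi$ can avoid the places where energy concentrates. Cut space-time into boxes of size $L$. The boxes with energy much larger than $L/T$ meet only a small fraction of the rays of $\phi$. We delete these rays, at a cost which is small in $L^2$.

The second point is that $Z$ behaves like a free wave in a box with energy less than $L^{-1/2}$. This follows from a trilinear estimate, and it allows $L$ to be almost $T^{2/3}$.

The third point is that the resonance between two free waves and $\phi$ is detuned by the curvature of the fronts of $\phi$. This gives a power gain, except on a fold where the detuning vanishes. The fold would require $L$ to be slightly larger than $T^{2/3}$. There we repeat the deletion of rays for a second test wave, and conclude by orthogonality.

Several tools are borrowed. The quadratic correction of the density in Section 2 is a variant of that of Gustafson--Nakanishi--Tsai \cite{GNT}. The continuation argument uses time derivatives and short-time Strichartz estimates, as in \cite{NW,KT}. Phase corrections along rays and testing against approximate solutions come from modified scattering \cite{Oz,IT}. The trilinear estimate follows the angular decomposition of Bejenaru--Herr--Holmer--Tataru \cite{BHHT}. In \eqref{ou} we use the continuity equation to turn an interaction with the vorticity into a derivative along the flow. For the compressible Euler equations this device appears in Wang \cite{Wang} and Zhang \cite{Zhang}.

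\subsection{Notations}
Constants in $\lesssim$ may depend on $h$ and $M$. We write $f\les g$ if $f\le C_\varepsilon\lambda^\varepsilon g$ for all $\varepsilon>0$, where $\lambda$ is the large parameter defined in Section 4. A quantity is \emph{negligible} if it is $O(\lambda^{-100})$. In Section 5 the parameter $R$ takes the place of $\lambda$. We fix absolute constants
\[
0<\delta_1\ll\delta_2\ll\delta_3\ll\delta_4\ll1 .
\]
A letter $C$ in an exponent is independent of them.

We put $u^\perp=(-u_2,u_1)$, $\QQ=\nabla\Delta^{-1}\dv$, $\PP=1-\QQ$, $f^+=f$ and $f^-=\bar f$. The $L^2_x$ inner product is $\la\cdot,\cdot\ra$, and $L^pL^q=L^p_tL^q_x$. The multiplier $S_K$ has a smooth radial symbol, equal to $1$ for $|\xi|\le K/2$ and to $0$ for $|\xi|\ge K$. We set $S=S_1$ and $P_N=S_{2N}-S_N$.

Direct computation gives
\begin{equation}\label{Lam}
\Lambda=\tfrac12|\xi|^2+c^2+\Lambda_1,\qquad V:=\nabla\Lambda=g\,\xi,\qquad g=\frac{c^2+|\xi|^2/2}{\Lambda}\sim1,\qquad \nabla^2\Lambda\sim I,
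\end{equation}
where $\Lambda_1$ is a smooth symbol of order $-2$. Thus $V$ is bi-Lipschitz. By stationary phase, $e^{-it\Lambda}$ obeys the dispersive and Strichartz estimates of the planar Schr\"odinger equation.

\subsection{Outline of the paper}
Section 2 contains the continuation theorem and the dispersive-transport system. Section 3 reduces Theorem \ref{main} to a H\"older estimate, and Section 4 reduces that estimate to one dyadic time interval. Section 5 treats boxes of small energy. The proof is completed in Section 6.

\section{Basic energy estimates and continuation theorem}
\subsection{Local existence and continuation}
Put $p=(1-S)\Delta^{-1}\dv(\omega u^\perp)$.

\begin{lemma}\label{lwp}
Smooth data have a unique maximal smooth solution.
\end{lemma}
\begin{proof}
Take as unknowns $\psi=1+w$, $\varpi$, and two vector fields $A^l,E^l$ with frequencies in $|\xi|\le1$. Set
\[
\rho=|\psi|^2,\quad \omega=\rho\varpi,\quad A=A^l+(1-S)\nabla^\perp\Delta^{-1}\omega,\quad u=A+\im(\nabla\psi/\psi).
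\]
Consider the system
\begin{equation}\label{aux}
i\partial_t\psi=H\psi+U\psi,\quad D_t\varpi=0,\quad \partial_tA^l=-E^l-S(\omega u^\perp),\quad \partial_tE^l=S\QQ(\rho u),
\end{equation}
where
\[
H=-\tfrac12\Delta-iA\cdot\nabla-\tfrac i2\dv A,\qquad U=\tfrac12|A|^2+h(\rho)-(1-S)\Delta^{-1}n+p .
\]
The data are $\psi=\sqrt{\rho_0}\exp(i(1-S)\Delta^{-1}\dv u_0)$, $\varpi=\omega_0/\rho_0$, $A^l=Su_0$ and $E^l=S\nabla\Phi_0$.

For $m\ge3$ let $\cN_m=\|w\|_{H^{m+1}}+\|\varpi\|_{H^m}+\|(A^l,E^l)\|_{L^2}$. It controls $A,U$ in $H^{m+1}$ and $u$ in $H^m$. Since $H$ is symmetric, the usual commutator estimates give
\begin{equation}\label{tame}
\frac d{dt}\cN_m\le C(1+\|\nabla u\|_{L^\infty})\cN_m ,
\end{equation}
where $C$ depends on $m$, $\|1/\rho\|_{L^\infty}$ and $\|(w,A,\varpi)\|_{W^{1,\infty}}$. Differences of solutions are estimated in the same way with one derivative less. The standard iteration for symmetric systems therefore solves \eqref{aux} uniquely, on an interval independent of $m$.

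The first equation in \eqref{aux} implies the continuity equation, and hence $E^l=S\nabla\Phi$. It follows that
\begin{equation}\label{Adot}
\partial_tA=-S\nabla\Phi-(S+(1-S)\PP)(\omega u^\perp).
\end{equation}
Adding the equation for $\nabla\arg\psi$ gives the second line of \eqref{QEP}, with $u\cdot\nabla u$ replaced by $\frac12\nabla|u|^2+\omega u^\perp$. Its curl shows that $\curl u=\omega$ persists, so we have a solution of \eqref{QEP}. Conversely, a smooth solution of \eqref{QEP} gives one of \eqref{aux}, by integrating the equations for $A^l$ and $\arg\psi$ in time.
\end{proof}

\begin{theorem}[Continuation theorem]\label{cont}
A smooth solution on $[0,T_*)$ with $T_*<\infty$ and $\frac12\le\rho\le2$ extends beyond $T_*$.
\end{theorem}
\begin{proof}
We use \eqref{aux}, and let constants depend on $T_*$ and the data. By the conservation laws and \eqref{aux}, the norms $\|w\|_{H^1}$, $\|U\|_{H^1}$ and $\|A\|_{W^{1,q}}$, $2\le q<\infty$, are bounded.

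\textbf{Step 1: a bound in $H^3$.} Put $f=\partial_t\psi$ and $\cN=2+\|f\|_{H^1}$. The equation gives $\|f\|_{H^{-1}}\lesssim1$ and $\|w\|_{H^3}\lesssim\cN$. Then \eqref{QEP} gives $\|D_tu\|_{L^2}\lesssim\cN$. By \eqref{Adot} and interpolation, for $2\le q<\infty$,
\begin{equation}\label{interp}
\|(u,\nabla w,\nabla U,\partial_tA)\|_{L^q}\lesssim\cN^{\frac12-\frac1q},\qquad \|(f,\nabla^2w)\|_{L^q}\lesssim\cN^{1-\frac1q}.
\end{equation}
By \eqref{vort}, every function $F$ satisfies
\begin{equation}\label{omF}
\partial_t(\omega F)=-\dv(\omega uF)+\omega D_tF .
\end{equation}
Let $\mathbf R$ denote any multiplier which is bounded on all $L^q$, $1<q<\infty$. We obtain
\begin{gather*}
\partial_tp=\mathbf R(\omega u\otimes u)+O_{H^1}(\cN),\qquad \partial_t^2A=\nabla\mathbf R(\omega u\otimes u)+O_{L^2}(\cN),\\
\partial_t(\omega u\otimes u)=\nabla O_{L^2}(\cN)+O_{L^{4/3}}(\cN^{5/4}).
\end{gather*}
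Now $i\partial_tf=Hf+g_1+g_2$, where
\[
g_2=-i\partial_tA\cdot\nabla w+\big(A\cdot\partial_tA+\mathbf R(\omega u\otimes u)\big)\psi,\qquad g_1=Uf+\psi\,O_{H^1}(\cN).
\]
We have $\|g_1\|_{H^1}\lesssim\cN\log\cN$. This follows from \eqref{interp}, the bound $\|U\|_{L^\infty}\lesssim\log\cN$, and the inequality $\|F\|_{L^q}\lesssim q\|F\|_{H^1}$ with $q\sim\log\cN$. The three identities above, H\"older's inequality and \eqref{interp} give
\[
\|g_2\|_{L^2}\lesssim\cN^{1/2},\qquad |\la\partial_tg_2,f\ra|+|\la(\partial_tH)f,f\ra|\lesssim\cN^2 .
\]
For instance, the worst term in $\la\partial_t^2A\cdot\nabla w,f\ra$ is bounded, after an integration by parts, by
\[
\|u\|_{L^6}^2\big(\|\nabla w\|_{L^6}\|\nabla f\|_{L^2}+\|\nabla^2w\|_{L^3}\|f\|_{L^3}\big)\lesssim\cN^2 .
\]
The modified energy $\mathcal H=\la Hf,f\ra+2\re\la g_2,f\ra$ equals $\frac12\|\nabla f\|_{L^2}^2+O(\cN^{3/2})$, and
\[
\frac{d\mathcal H}{dt}=\la(\partial_tH)f,f\ra+2\re\la Hf+g_2,-ig_1\ra+2\re\la\partial_tg_2,f\ra\lesssim\cN^2\log\cN .
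\]
Hence $\cN$ is bounded.

\textbf{Step 2: the velocity is Lipschitz.} Now $f\in L^\infty H^1$ and $(i\partial_t+\frac12\Delta)f\in L^\infty L^2$. The Strichartz estimate on intervals of length $K^{-1}$, summed over these intervals, gives $\|P_Kf\|_{L^3L^6}\lesssim K^{-2/3}$. So $f\in L^3C^{1/4}$. Since $\rho\dv u=-2\re(\bar\psi f)-u\cdot\nabla\rho$, also $\dv u\in L^3C^{1/4}$. The logarithmic inequality \cite{BKM} and \eqref{vort} give
\begin{gather*}
\|\nabla u\|_{L^\infty}\lesssim\|\dv u\|_{C^{1/4}}+\log(2+\|\nabla\varpi\|_{L^\infty}),\\
\|\nabla\varpi(t)\|_{L^\infty}\lesssim\exp\int_0^t\|\nabla u\|_{L^\infty}.
\end{gather*}
By Gronwall's lemma $\nabla u\in L^1L^\infty$, and $\varpi$ and $A$ are uniformly Lipschitz. We conclude by \eqref{tame}.
\end{proof}

\subsection{The reduction to a dispersive-transport system}
For estimates uniform in time we need a different gauge, and we now redefine $w$ and $A$. Let $\theta_0=(1-S)\Delta^{-1}\dv u$. In the rest of the paper we consider smooth solutions whose data satisfy \eqref{dataM} and \eqref{dataE}, with $\epsilon\le1$, on a time interval where
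\begin{equation}\label{boot}
\|n\|_{L^\infty}+\|\theta_0\|_{L^\infty}\le\epsilon_0 .
\end{equation}
Here $\epsilon_0$ is a small constant which depends only on $h$. Put $v=\PP u$. The conservation laws give
\begin{equation}\label{cons}
\|n\|_{H^1}+\|u\|_{L^2}+\|\nabla\Phi\|_{L^2}\lesssim\epsilon,\qquad \|\omega\|_{L^1\cap L^\infty}+\|v\|_{H^1\cap L^\infty}\lesssim1 .
\end{equation}

Let $\cM$ be the class of convolutions with measures that have finite moments of all orders. It contains the constants and the smooth symbols of negative order. A multiplier is \emph{low} if its symbol is bounded and supported in $|\xi|\le1$, and its kernel is $O(\la x\ra^{-2})$. An example is $S\QQ$. Finally, $\cK$ denotes convolution with some positive measure that has a finite moment of order $10^4$.

\begin{lemma}\label{system}
There are $w=w_1+iw_2$, a gradient field $a$, and $Z=(z,z')$ with values in $\mathbb C\times\mathbb C^2$, such that the following hold with $A=v+a$.

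$\mathrm{(1)}$ We have $\rho=|1+w|^2$, $w_2=\re z$ and $a=\re z'$. The frequencies of $z$ lie in $|\xi|\ge\frac12$, and those of $z'$ in $|\xi|\le1$. Moreover
\begin{gather}
\rho u=\nabla w_2+A+j_2,\qquad j_2=\im(\bar w\nabla w)+nA,\label{current}\\
|w|\lesssim\cK|Z|,\qquad |\nabla w|\lesssim\cK(|Z|+|\nabla Z|),\notag\\
\|Z\|_{H^1}\lesssim\epsilon,\qquad \|n\|_{L^\infty}+\|\theta_0\|_{L^\infty}\lesssim\|Z\|_{L^\infty}\lesssim1,\qquad \|z|_{t=0}\|_{H^2}\lesssim1 .\notag
\end{gather}

$\mathrm{(2)}$ With $\Pi=-((1-S)\Delta^{-1}\dv,\,S\QQ)$,
\begin{equation}\label{Zeq}
(\partial_t+i\Lambda)Z=\sum M_0F+\Pi(\omega u^\perp).
\end{equation}
The sum is finite. Each $M_0$ is in $\cM$ or is low, and in the equation for $z$ it is in $\cM$. With $M_1,M_2\in\cM$ and $|\beta|\le1$, each $F$ has one of the following types.
\begin{itemize}
\item[(Q)] $F=M_1Z^\pm\,\partial^\beta M_2Z^\pm$. If $|\beta|=1$, then $M_0$ or $M_1$ is low.
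\item[(V)] $F=v_k\,\partial^\beta M_2Z^\pm$, or $F=|v|^2$.
\item[(C)] $|F|\lesssim\cK(|Z|^3+|v|^3)+\cK|Z|\cdot\cK|p|$.
\end{itemize}

$\mathrm{(3)}$ We have $\|\partial_ta\|_{L^2}\lesssim1$, and
\begin{equation}\label{zeq}
(\partial_t+i\Lambda)z=-A\cdot\nabla z+\mathcal R,\qquad \|\mathcal R\|_{B^1_{1,\infty}}\lesssim1 .
\end{equation}
\end{lemma}
\begin{proof}
\textbf{Step 1: the gauge.} By \eqref{boot} and a contraction argument, the equation
\[
\theta+S(\sqrt\rho\sin\theta-\theta)=\theta_0
\]
has a solution $\theta\in H^1$ which is small in $L^\infty$ and smooth in $(t,x)$. Define
\[
1+w=\sqrt\rho\,e^{i\theta},\quad \nabla\zeta=\QQ u+\nabla(w_2-\theta),\quad a=S\nabla\zeta,\quad \sigma=n-(1-S)|w|^2=2w_1+S|w|^2 .
\]
Then $(1-S)\zeta=w_2$ and $u=A+\nabla\theta$, which gives \eqref{current}. Identities that contain $\zeta$ or $\Delta^{-1}$ are understood after applying $\nabla$ or $1-S$. Put
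\[
Z=\big((1-S),\,S\nabla\big)\big(\zeta-i\Lambda(-\Delta)^{-1}\sigma\big).
\]
Then $\sigma=\Lambda^{-1}\im(\Delta z+\dv z')$ is obtained from $Z^\pm$ by operators in $\cM$. Since $\|w\|_{L^\infty}\lesssim\epsilon_0$, the relation $2w_1=\sigma-S|w|^2$ and a Neumann series give $|w|\lesssim\cK|Z|$. The rest of (1) follows from these formulas and \eqref{cons}.

\textbf{Step 2: the equations.} Let $\mathcal Af=A\cdot\nabla f+\frac12f\dv a$, and let
\[
\Gamma=\tfrac12|A|^2+h(\rho)+\Phi+\Delta^{-1}\dv(\omega u^\perp).
\]
For $\psi=1+w$, the system \eqref{QEP} gives
\[
i\partial_t\psi=-\tfrac12\Delta\psi-i\mathcal A\psi+W\psi,\qquad W=\Gamma+S\partial_t\zeta .
\]
We take real and imaginary parts, and use the continuity equation for $Sn$. This yields
\begin{align}
\partial_t\zeta&=\tfrac12\Delta w_1-\Gamma-\mathcal Aw_2-Ww_1,\label{zeta}\\
\partial_t\sigma&=-\Delta\zeta+2(1-S)(Ww_2-\mathcal Aw_1)-S\dv j_2,\label{sigma}\\
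W+S(w_1W)&=(1-S)\Gamma+\tfrac12S\Delta w_1-S\dv(Aw_2)+\tfrac12S(w_2\dv a).\label{Weq}
\end{align}
The linear part of the right side of \eqref{zeta} is $-\Lambda^2(-\Delta)^{-1}\sigma$. This gives the left side of \eqref{Zeq}.

\textbf{Step 3: the nonlinear terms.} By \eqref{Weq} and a Neumann series, $\|W\|_{H^1}\lesssim1$ and
\[
|W-M_1\sigma|\lesssim\cK(|Z|^2+|v|^2+|p|)\quad\text{for some }M_1\in\cM .
\]
Substitute this, $2w_1=\sigma-S|w|^2$ and $n=\sigma+(1-S)|w|^2$ in \eqref{zeta} and \eqref{sigma}. A derivative of $w$ occurs only in $A\cdot\nabla w$ and in $S\dv j_2$. In the latter, the cubic term $S|w|^2\,\nabla w_2$ equals $\nabla(w_2S|w|^2)-w_2\nabla S|w|^2$, and the gradient is absorbed by the low multiplier. This proves (2), and the bound for $\partial_ta$ follows.

Finally, $(1-S)(2\Lambda(-\Delta)^{-1}-1)$ has order $-2$, so $w_2-iw_1-z$ is bounded in $H^2$. Apart from $-A\cdot\nabla z$, the equation for $z$ therefore contains only products of $H^1$ functions, multipliers in $\cM$ applied to such products, and multipliers of order at most $-1$ applied to $L^1$ functions. These are bounded in $B^1_{1,\infty}$.
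\end{proof}

We shall measure local energy by the density
\begin{equation}\label{dens}
\cE=|Z|^2+|\nabla Z|^2+|u|^2+|v|^2+|\omega|,\qquad \int\cE\,dx\lesssim1 ,
\end{equation}
and its averages
\[
\cE_R(t,x)=\int\Big\la\frac{x-x'}R\Big\ra^{-2}\cE(t,x')\,dx' .
\]
At a given scale $R$ we write $v^\sharp=S_{1/R}v$ and $v^\flat=v-v^\sharp$. Let $m_R$ be defined like $\cE_R$, with $|\omega|$ in place of $\cE$. Then
\begin{equation}\label{vsplit}
|\partial^\beta S_{1/R}(v,a)|\lesssim R^{-1-|\beta|}\cE_R^{1/2},\quad |\partial_tm_R|\lesssim R^{-1}\cE_R,\quad \|v^\flat\|_{L^2(B(x,CR))}\les m_R(t,x),
\end{equation}
the last bound holding up to a negligible error. The first bound is the Cauchy--Schwarz inequality. The second follows from \eqref{vort} and $|\omega u|\lesssim\cE$. For the third, note that $v^\flat$ is the convolution of $\omega$ with a kernel of size $|x|^{-1}\la x/R\ra^{-10}$. The part of the kernel in a disc of negligible radius can be dropped, and Minkowski's inequality applies to the rest. The same argument bounds $p$ locally in $L^2$ by $\omega u$ in $L^1$.

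\section{Reduction to a uniform H\"older estimate}
\begin{proposition}\label{holder}
There is $\alpha>0$ such that, if \eqref{boot} holds on $[0,t_0]$, then
\[
\|P_Nz(t_0)\|_{L^\infty}\lesssim N^{-\alpha}\qquad\text{for all dyadic }N\ge1 .
\]
The constant is independent of $t_0$ and $\epsilon$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{main} by Proposition \ref{holder}]
At $t=0$, interpolation bounds the left side of \eqref{boot} by $C\epsilon^{1/2}$. As long as \eqref{boot} holds, Lemma \ref{system}, Bernstein's inequality and Proposition \ref{holder} give
\[
\|n\|_{L^\infty}+\|\theta_0\|_{L^\infty}\lesssim\|Z\|_{L^\infty}\lesssim\epsilon+\sum_N\min(\epsilon,N^{-\alpha})\lesssim\epsilon^{1/2}.
\]
For small $\epsilon_*$ this improves \eqref{boot}. By continuity, \eqref{boot} holds throughout the lifespan, and by Theorem \ref{cont} the lifespan is infinite. The functions $Z$, $\sigma$, $w$ and $\rho$ are then bounded in $C^\alpha$. Negative times follow from the symmetry $(t,u)\mapsto(-t,-u)$.
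\end{proof}

\section{Reduction to a dyadic time interval}
We translate in space and reverse time about $t_0$. Thus the solution is defined on $[0,t_0]$, it satisfies $\|z(t_0)\|_{H^2}\lesssim1$, and we must bound $P_Nz(0,0)$. We may assume that $N$ is large. We set $\cE=0$ for $t\notin[0,t_0]$.

\subsection{Test waves}
The \emph{wave with amplitude $b$} is $\mathcal F^{-1}(e^{-it\Lambda}b)$. Suppose that $b$ is supported in $|\xi|\sim N$ and that $|\partial^\beta b|\lesssim\varrho^{-|\beta|}$ for all $\beta$, where $t^{-1/2}\lesssim\varrho\le N$. Stationary phase and \eqref{Lam} give, for all $j$,
\begin{equation}\label{disp}
|\mathcal F^{-1}(e^{-it\Lambda}b)(x)|\lesssim t^{-1}\big\la t^{-1/2}\dist(x,tV(\supp b))\big\ra^{-j}.
\end{equation}

Let $T$ range over the numbers $2^{-j}t_0\ge N^{-5/4}$, $j\ge1$. Put
\[
X=NT,\qquad\lambda=N+X,\qquad
L=\begin{cases}N^{1/10}T^{1/2},&T<1,\\ X^{2/3-\delta_2},&T\ge1,\end{cases}\qquad L_1=\lambda^{\delta_3}L .
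\]
Then $T/L^2\lesssim\lambda^{-1/5}$ and $L/X\lesssim\lambda^{-1/4}$. For $R\in\{L,L_1\}$ let $\tau_R=\min(R,T)$, and define
\begin{gather*}
\bar\cE_R(t,x)=\tau_R^{-1}\int_{|t'-t|\le3\tau_R}\cE_R(t',x)\,dt',\\
\Xi(\xi)=\sum_{R\in\{L,L_1\}}\frac{X^2}{R^2T}\int_T^{2T}(\cE_R+\bar\cE_R)(t,tV(\xi))\,dt .
\end{gather*}
By \eqref{dens}, $\int_{|\xi|\le4N}\Xi\lesssim N^2\log\lambda$. Also, $\Xi$ changes by a bounded factor over distances $O(L/T)$.

We call $\xi$ \emph{good} if $N/2\le|\xi|\le2N$ and $\Xi(\xi)\le\lambda^{\delta_1}$. Choose cutoffs $\chi_T$ and $\tilde\chi_T$ which are smooth at scale $L/T$ and supported within $2L/T$ of the good set. We require $\chi_T=1$ on the good set and $\tilde\chi_T=1$ on $\supp\chi_T$. The good region is
\[
\cG=\{(t,x):\ T\le t\le2T,\ \dist(x,tV(\supp\chi_T))\le L\}.
\]

For $t\in[T,2T]$ we split $v=v^\sharp+v^\flat$ at scale $L$, and put
\[
B=\begin{cases}v^\sharp+S_{1/L}a,&T\le N^{1/4},\\ v^\sharp,&T>N^{1/4},\end{cases}
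\qquad \partial_t\Theta(t,\xi)=\tilde\chi_T(\xi)\,\xi\cdot B(t,tV(\xi)).
\]
The phase $\Theta$ is continuous in $t$, and vanishes before the first of these intervals. Let $b_0$ be the symbol of $P_N$. We denote by $\phi^0$ the wave with amplitude $b_0e^{-i\Theta}$. On $[T,2T]$ we denote by $\phi$ the wave with amplitude $b=\chi_Tb_0e^{-i\Theta}$. Finally, put
\[
\varrho=\lambda^{-\delta_1}L/T\quad(T<1),\qquad \varrho=\lambda^{-\delta_1}\min(L/T,N^{1/10})\quad(T\ge1),
\]
so that $T\varrho^2\ge1$ and $L\varrho\ge\lambda^{1/6}$.

\begin{lemma}\label{test}
The following hold on $[T,2T]$.

$\mathrm{(1)}$ $|\la z,\phi^0-\phi\ra|\les\lambda^{-\delta_1/2}$.

$\mathrm{(2)}$ If $(t,x)\in\cG$ and $R\in\{L,L_1\}$, then $\tau_R^{-1}\int_{|t'-t|\le2\tau_R}\cE_R(t',x)\,dt'\lesssim\lambda^{\delta_1}R/X$.

$\mathrm{(3)}$ For all $\beta$, we have $|\partial_\xi^\beta b|\lesssim\varrho^{-|\beta|}$ and
\[
|\partial_\xi^\beta(b(t)-b(t'))|\lesssim(\lambda^{\delta_1}|t-t'|/T)^{1/2}\varrho^{-|\beta|}.
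\]
In particular $|\phi|\lesssim T^{-1}$, the wave $\phi$ is negligible outside $\cG$, and
\begin{equation}\label{pair}
|\la F,\phi\ra|\lesssim X^{-1}\|F\|_{B^1_{1,\infty}}.
\end{equation}

$\mathrm{(4)}$ $\|(\partial_t+i\Lambda)\phi+\dv(B\phi)\|_{H^{-1}}\lesssim\lambda^{-1/6}T^{-1}$.

$\mathrm{(5)}$ $\|v^\flat\phi\|_{L^2}\lesssim\lambda^{-1/10}T^{-1}$.
\end{lemma}
\begin{proof}
The points of $\supp b_0$ which are not good have measure $\les N^2\lambda^{-\delta_1}$. Together with $\|z\|_{H^1}\lesssim1$, this gives (1).

A ray $tV(\xi)$ stays within $O(R)$ of a given point on it for a time $R/N\le\tau_R$. So the left side of (2) is at most $C\frac NR\cdot\frac{R^2T}{X^2}\Xi(\xi)$ for some $\xi\in\supp\chi_T$. This gives (2).

For $\xi\in\supp\tilde\chi_T$ and an interval $I\subset[T,2T]$, the Cauchy--Schwarz inequality gives
\[
\frac NL\int_I\cE_L(t,tV(\xi))^{1/2}dt\lesssim(\lambda^{\delta_1}|I|/T)^{1/2}.
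\]
By \eqref{vsplit}, this bounds the increment of $\Theta$ over $I$, and each derivative in $\xi$ costs a factor $T/L$. There are $O(\log\lambda)$ earlier intervals, on which a derivative costs at most $(\lambda^{\delta_1}\varrho)^{-1}$. This proves the bounds for $b$. The rest of (3) follows from \eqref{disp}.

For (4), write
\[
e^{it\Lambda(\xi)}\widehat{B\phi}(\xi)-B(t,tV(\xi))b(\xi)=\frac1{4\pi^2}\int\hat B(\eta)e^{itV(\xi)\cdot\eta}s(\xi,\eta)\,d\eta,
\]
where $s=e^{it(\Lambda(\xi)-\Lambda(\xi-\eta)-V(\xi)\cdot\eta)}b(\xi-\eta)-b(\xi)$. For $|\eta|\le2/L$ we have
\[
|\partial_\eta^\beta s|\lesssim\big(TL^{-2}+(L\varrho)^{-1}\big)L^{|\beta|}\lesssim\lambda^{-1/6}L^{|\beta|}.
\]
So the integral is bounded by $\lambda^{-1/6}$ times an average of $|B|$ at scale $L$ about $tV(\xi)$. Its $L^2_\xi$ norm is $O(\lambda^{-1/6}T^{-1})$. The definition of $\Theta$ now gives (4).

Finally, (2) and \eqref{vsplit} give $m_L\lesssim\lambda^{\delta_1}L/X$ on $\cG$. The sum of $m_L$ over the points of $L\mathbb Z^2$ with $|x|\lesssim X$ is $\les1$. Hence $\int_{\{x:(t,x)\in\cG\}}|v^\flat|^2dx\les\lambda^{\delta_1}L/X$, which gives (5).
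\end{proof}

\subsection{The estimate on one interval}
\begin{proposition}\label{dyadic}
There is $\alpha>0$ such that, for every $T$ as above,
\[
\big|\la z,\phi\ra(2T)-\la z,\phi\ra(T)\big|\lesssim\lambda^{-2\alpha}.
\]
\end{proposition}

\begin{proof}[Proof of Proposition \ref{holder} by Proposition \ref{dyadic}]
We have $P_Nz(0,0)=\la z,\phi^0\ra(0)$. Since $\|\phi^0\|_{L^2}\lesssim N$, we also have $|\la z,\phi^0\ra(t_0)|\lesssim N^{-1}$.

On the initial segment, of length at most $2N^{-5/4}$, the wave $\phi^0$ is free. By \eqref{zeq},
\[
\Big|\frac d{dt}\la z,\phi^0\ra\Big|\lesssim N+N^{-1}\min(N^2,t^{-1}).
\]
So this segment contributes $O(N^{-1/4})$. We may assume $\alpha<\delta_1/4$. By Lemma \ref{test}(1) and Proposition \ref{dyadic}, the other intervals contribute at most $C\sum_T(N+NT)^{-2\alpha}\lesssim N^{-\alpha}$.
\end{proof}

\section{Regularity in boxes of small energy}
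\subsection{Function spaces}
For an interval $I$, let $\|f\|_{\cV(I)}$ be the sum of $\|f\|_{L^\infty L^2}$ and the $2$-variation of $e^{it\Lambda}f(t)\in L^2$ on $I$. We extend functions by zero outside $I$. An \emph{atom} is a function $\sum_k1_{I_k}e^{-it\Lambda}g_k$, with disjoint intervals $I_k$ and $\sum\|g_k\|_{L^2}^2\le1$. Atoms are bounded in $\cV$, and directly from the definitions,
\begin{equation}\label{dual}
\|f\|_{\cV(I)}\lesssim\inf_{t\in I}\|f(t)\|_{L^2}+\sup_{G\text{ atom}}\Big|\int_I\la(\partial_t+i\Lambda)f,G\ra\,dt\Big| .
\end{equation}
Let $C_{\le\mu}$ be a smooth cutoff to the time frequencies $|\tau|\le\mu$ of $e^{it\Lambda}f$, and let $C_{>\mu}=1-C_{\le\mu}$. The operators $C_{\le\mu}$ and $\mu^{-1}(\partial_t+i\Lambda)C_{\le\mu}$ are bounded on $\cV$. We recall from \cite[Section 2]{HHK} that
\begin{equation}\label{Vfacts}
\|f\|_{L^rL^q}\lesssim\|f\|_\cV\quad\Big(\frac1r+\frac1q=\frac12,\ r>2\Big),\qquad \|C_{>\mu}f\|_{L^2L^2}\lesssim\mu^{-1/2}\|f\|_\cV .
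\end{equation}
If $|I|\le R$, a dyadic decomposition in $\tau$ then gives
\begin{equation}\label{super}
C_{\le\mu}f=\int_{|\tau|\le\mu}e^{it\tau}e^{-it\Lambda}f_\tau\,d\tau,\qquad \int\|f_\tau\|_{L^2}d\tau\lesssim\log(2+\mu R)\|f\|_{\cV(I)} .
\end{equation}

The goal of this section is the following result.

\begin{proposition}\label{box}
Let $\delta>0$ and let $R$ be large, depending on $\delta$. Let $J\subset[0,t_0]$ be an interval with $R/2\le|J|\le R$. Suppose that
\[
R^{-10}+\frac1{|J|}\int_J\cE_R(t,x_0)\,dt\le e\le R^{-\frac12-\delta}.
\]
$\mathrm{(1)}$ If $\chi_0$ is a cutoff supported in $B(x_0,10R)$ and smooth at scale $R$, then $\|\chi_0Z\|_{\cV(J)}\les e^{1/2}$.

$\mathrm{(2)}$ For $F$ of type $\mathrm{(V)}$, let $F^\sharp$ be obtained by replacing $v$ with $v^\sharp=S_{1/R}v$. Let $F'$ be $F-F^\sharp$, or a term of type $\mathrm{(C)}$, or $\omega u$. If $G$ is supported in $J\times B(x_0,10R)$, then
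\[
\Big|\iint F'G\Big|\les R^{3/4}e\,\|G\|_{W^{1,\infty}(J\times\R^2)},\qquad \Big|\iint F^\sharp G\Big|\lesssim e\,\|G\|_{L^\infty L^2}.
\]
\end{proposition}

\subsection{A trilinear estimate}
We use the nonlinear Loomis--Whitney inequality \cite{BCW,BHT,KSt} in the global form of Kinoshita--Schippa \cite[Section 4]{KS}. Let $\Sigma_1,\Sigma_2,\Sigma_3\subset\R^3$ be $C^{1,1}$ graphs over open convex sets. Suppose that the determinant of their unit normals is at least $d$ in absolute value, at all triples of points. Then
\[
\|f*g\|_{L^2(\Sigma_3)}\le Cd^{-1/2}\|f\|_{L^2(\Sigma_1)}\|g\|_{L^2(\Sigma_2)},
\]
with an absolute constant $C$. We apply this to translates of the graph of $\Lambda$ over bounded convex sets $U_i$, on each of which $\la\xi\ra$ is constant up to a bounded factor. Write $V_i=V(\xi_i)$, and let
\[
\mathfrak d=V_1\wedge V_2+V_2\wedge V_3+V_3\wedge V_1
\]
be the determinant of the vectors $(1,V_i)$. If $|\mathfrak d|\ge D$ on $U_1\times U_2\times U_3$, then for all $\tau$ and all $g_i$ supported in $U_i$,
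\begin{equation}\label{LW}
\iint|g_1(\xi_1)g_2(\xi_2)g_3(\xi_1+\xi_2)|\,\delta_\tau\big(\Lambda(\xi_1+\xi_2)-\Lambda(\xi_1)-\Lambda(\xi_2)\big)\lesssim D^{-1/2}\prod\|g_i\|_{L^2}.
\end{equation}
Here $\delta_\tau$ is the Dirac mass at $\tau$. The factors $\la V_i\ra$ from the surface measures cancel those from the unit normals.

\begin{lemma}\label{det}
There is $c_0>0$ with the following property. Let $\xi_3=\xi_1+\xi_2$ and $K=1+\max|\xi_i|$, and suppose that $|\Lambda(\xi_3)-\Lambda(\xi_1)-\Lambda(\xi_2)|\le c_0K^2$. Then $|\xi_3|\sim K$ and $|\mathfrak d|\sim|\xi_1\wedge\xi_2|$.
\end{lemma}
\begin{proof}
The first claim follows from $\Lambda\ge1=\Lambda(0)$ and $\Lambda\sim\la\xi\ra^2$. With $g_i=g(\xi_i)$ as in \eqref{Lam},
\[
\mathfrak d=-g_1g_2g_3\,(g_1^{-1}+g_2^{-1}-g_3^{-1})\,\xi_1\wedge\xi_2 .
\]
If $K$ is large, then $g_3$ and one of $g_1,g_2$ are close to $1$, so the bracket is $\gtrsim1$. At an exact resonance $|\xi_3|>|\xi_1|,|\xi_2|$, and the bracket equals
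\[
\sum_{i=1,2}\Lambda(\xi_i)\Big(\frac1{c^2+|\xi_i|^2/2}-\frac1{c^2+|\xi_3|^2/2}\Big)>0 .
\]
For bounded $K$ we conclude by compactness.
\end{proof}

\begin{lemma}\label{tri}
Let $|I|\le R$ and $\|f_i\|_{\cV(I)}\le1$. Then $|\iint f_1^\pm f_2^\pm f_3^\pm|\les R^{1/4}$. If in addition $f_2$ has frequencies in $|\xi|\le1$ and $\|\nabla f_1\|_{L^2L^2}\le R^{1/2}$, then $|\iint\nabla f_1^\pm f_2^\pm f_3^\pm|\les R^{1/4}$.
\end{lemma}
\begin{proof}
Decompose dyadically according to the size $K\ge1$ of the largest frequency. Put $m=1$ in the first estimate and $m=K$ in the second. In the second we may assume that $K$ is large.

If $m=K\ge R^{1/2}$, the group velocities of $f_2$ and $P_Kf_3$ differ by about $K$. The bilinear $L^2$ estimate for transverse waves gives $\|f_2^\pm P_Kf_3^\pm\|_{L^2L^2}\lesssim K^{-1/2}\log^2(KR)$, by \eqref{super} and \eqref{Vfacts} with $\mu=K^2$. These $K$ contribute $\les R^{1/4}$. For all other $K$ it suffices to prove the bound $(m/K)^{1/2}R^{1/4}\log^C(KR)$.

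Let $\mu$ be a small multiple of $c_0K^2$. By \eqref{Vfacts}, a term containing some $C_{>\mu}f_i$ is $O(m/K)$. In the remaining term the three frequencies can be labelled so that they satisfy the hypothesis of Lemma \ref{det}, with $|\xi_2|\le|\xi_1|\sim|\xi_3|\sim K$. Put $D_0=mKR^{-1/2}$.

\textbf{Step 1: $|\xi_1\wedge\xi_2|\sim D\ge D_0$.} Let $|\xi_2|\sim k$, where $D/K\lesssim k\lesssim K$. Cut the three frequency planes into polar rectangles whose radii have ratio $1+c_1$, with $c_1$ small. The angular width is $c_1D/K^2$ for $\xi_1$ and $\xi_3$, and $c_1D/(Kk)$ for $\xi_2$. A rectangle for $\xi_1$, or one for $\xi_3$, determines the other two up to $O(1)$ choices.

On an interacting triple of rectangles, and on their convex hulls, each $V_i\wedge V_j$ varies by $O(c_1D)$. So $|\mathfrak d|\gtrsim D$ there, by Lemma \ref{det}. We apply \eqref{super} and \eqref{LW}, and sum over the rectangles by the Cauchy--Schwarz inequality. Summing over $k$ and $D$ gives $mD_0^{-1/2}\log^C(KR)$, as required.

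\textbf{Step 2: $|\xi_1\wedge\xi_2|\le D_0$.} We place one factor in $L^2L^2$, where its norm is $O(R^{1/2})$. If $m=1$ we choose the one with frequency $\xi_1$. If $m=K$ we choose the differentiated one, whose frequency is $\xi_1$ or $\xi_3$.

Fix this frequency. Then $\xi_2$ lies in a strip of width $O(D_0/K)$ parallel to it. The derivative of $\Lambda(\xi_3)-\Lambda(\xi_1)-\Lambda(\xi_2)$ along the strip has size $\gtrsim K$. For fixed $\xi_1$ this follows from convexity, and for fixed $\xi_3$ from $|\xi_2|\le1$. So the resonance measure of the strip is $O(D_0/K^2)$. By the Cauchy--Schwarz inequality and \eqref{super}, the contribution is $\lesssim R^{1/2}D_0^{1/2}K^{-1}\log^2(KR)$, as required.
\end{proof}

\subsection{The proof of Proposition \ref{box}}
Let $x_0=0$. The exponents $\infty-$, $2\pm$ and $1+$ stand for exponents arbitrarily close to $\infty$, $2$ and $1$. Since $e\ge R^{-10}$, they cause only losses allowed by $\les$. For example, $\|f\|_{L^2L^{\infty-}}\les\|f\|_\cV$ on $J$. We omit negligible errors, such as the tails of kernels in $\cM$ or $\cK$ at distance $R^{1/4}$.

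By \eqref{vsplit}, $\sup_Jm_R(t,0)\lesssim e$. Therefore, on $J\times B(0,100R)$,
\begin{equation}\label{small}
\begin{gathered}
\|\cE^{1/2}\|_{L^2L^2}\lesssim(Re)^{1/2},\qquad \|\omega\|_{L^\infty L^q}\lesssim e^{1/q},\qquad \|v^\flat\|_{L^\infty L^{2+}}\les e,\\
\|v^\sharp\|_{L^2L^\infty}\lesssim(e/R)^{1/2},\qquad \|\omega u\|_{L^2L^{1+}}+\|p\|_{L^2L^2}\les R^{1/2}e .
\end{gathered}
\end{equation}

\textbf{Step 1: a thin wall.} Put $\ell=R^{1/4}$. For $s\in[20R,30R]$ let $d(x)=\big|\max(|x_1|,|x_2|)-s\big|$, and let
\[
\mathsf w(x)=\frac{\ell}{\ell+d(x)}\la x/R\ra^{-1}.
\]
The average of $\mathsf w$ over $s$ is $\les\frac\ell R\la x/R\ra^{-2}$. So we can fix $s$ such that
\begin{equation}\label{wall}
\int_J\int\mathsf w\,\cE\les\ell e\le e^{1/2}.
\end{equation}
Let $\chi=\chi_1(x_1)\chi_1(x_2)$ be smooth at scale $\ell$, equal to $1$ on $[-s,s]^2$, and supported in $[-s-\ell,s+\ell]^2$. Define $\chi^-$ in the same way, with $s-2\ell$ in place of $s$. Put $Y=\chi Z$.

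Choose $t_1\in J$ with $\|Y(t_1)\|_{L^2}^2\lesssim e$. For an interval $I$ with $t_1\in I\subset J$, let $y=e^{1/2}+\|Y\|_{\cV(I)}$. We claim that $y\le1$ implies
\begin{equation}\label{claim}
y\les e^{1/2}+R^{1/4}y^2+R^{1/2}e\,y .
\end{equation}
The quantity $y$ depends continuously on $I$, and $R^{1/2}e\le R^{-\delta}$. So \eqref{claim} gives $y\les e^{1/2}$ for $I=J$. To prove it we use \eqref{dual}. Let $G$ be an atom on $I$.

\textbf{Step 2: the linear commutator.} By \eqref{Lam} and Taylor's formula,
\[
i[\Lambda,\chi]Z=\sum_{k=1,2}(\partial_k\Lambda)(D)(Z\partial_k\chi)+O\big(\ell^{-2}1_{d\le2\ell}\,\cK|Z|\big).
\]
Since $|\partial_1\Lambda|\sim|\xi_1|$, Plancherel's theorem in $(t,x_2)$ gives the local smoothing estimate $\||D_1|^{1/2}G\|_{L^\infty_{x_1}L^2_{t,x_2}}\lesssim1$. Splitting at $|\xi_1|=R^{-1/2}$ and using Bernstein's inequality, we also get $\|G\|_{L^\infty_{x_1}L^2_{t,x_2}}\lesssim R^{1/4}$. The same holds with $x_1$ and $x_2$ exchanged.

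Now $|\partial_1\Lambda|\lesssim\la\xi_1\ra|\xi_1|^{1/2}$. So the term $k=1$, tested against $G$, is at most
\[
C\|(1+\partial_1)(Z\partial_1\chi)\|_{L^1_{x_1}L^2_{t,x_2}}\les\ell^{-1/2}(\ell e)^{1/2}=e^{1/2}.
\]
The term $k=2$ is the same. The remainder contributes $\les\ell^{-2}(\ell e)^{1/2}\ell^{1/2}R^{1/4}=e^{1/2}$.

\textbf{Step 3: the nonlinearity near the wall.} Each $F$ in \eqref{Zeq} is $O(\cK\cE)$. If $M_0$ is not low, then also the $L^2$ norm of $F$ on a unit disc is $\les$ the integral of $\cK\cE$ over the doubled disc. This follows from Sobolev's inequality, the remark on $p$ after \eqref{vsplit}, and the elliptic bound
\[
\|v\|_{L^\infty(B_1)}\lesssim\|v\|_{L^2(B_2)}+\|\omega\|_{L^1(B_2)}^{1/2}.
\]
If $M_0$ is low, the $L^2$ norm of its kernel centred at $x$, taken over the other side of the wall, is $O(\mathsf w(x))$. In both cases \eqref{wall} gives
\[
\|\chi M_0F-M_0(\chi^-F)\|_{L^1L^2}\les e^{1/2}.
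\]
The same holds for $\Pi(\omega u^\perp)$. With the same error, for $F$ of type (Q) we may replace $\chi^-F(Z,Z)$ by $F(Y,Y)$. In the other terms we may replace $Z$ by $Y$ on the support of $\chi^-$.

\textbf{Step 4: types (Q), (V) and (C).} The function $M_0^*G$ is a bounded multiple of an atom. By Lemma \ref{tri}, the terms of type (Q) contribute $\les R^{1/4}y^2$. By \eqref{small}, those of type (V) contribute at most
\[
\big(\|v^\flat\|_{L^\infty L^{2+}}\|M_0^*G\|_{L^2L^{\infty-}}+\|v^\sharp\|_{L^2L^\infty}\|M_0^*G\|_{L^\infty L^2}\big)(Re)^{1/2}\les R^{1/2}e^{3/2}+e .
\]
The term $|v|^3\lesssim|v|^2$ is treated in the same way. By the $L^4L^4$ Strichartz estimate, the other terms of type (C) contribute $\les y^3+R^{1/2}e\,y$.

\textbf{Step 5: the term $\omega u$.} Let $K=R^{1/2}$ and $E=(1-S_K)\nabla\Phi$. The continuity equation says that $\partial_t\nabla\Phi=\QQ(\rho u)$. By \eqref{current},
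\[
(1-S_K)\nabla w_2=\partial_tE-(1-S_K)\QQ j_2 .
\]
Using $u=\rho u-nu$ and \eqref{omF}, we obtain
\begin{equation}\label{ou}
\omega u=\partial_t(\omega E)+\partial_k(\omega u_kE)+\omega(v+F_1+F_2),
\end{equation}
where
\[
F_1=a+S_K\nabla w_2,\qquad F_2=j_2-nu-(1-S_K)\QQ j_2-u\cdot\nabla E .
\]
The operators $(1-S_K)\QQ$ and $n\mapsto\nabla E$ are singular integrals with rapidly decaying kernels. On $I\times\supp\chi^-$ we therefore have
\begin{gather*}
\|F_1\|_{L^2L^{\infty-}}\les Ky,\qquad \|F_2\|_{L^1L^{2-}}\les(Re)^{1/2}y,\\
\|E\|_{L^\infty L^\infty}\lesssim K^{-1},\qquad \|E\|_{L^2L^2}\lesssim K^{-2}(Re)^{1/2}.
\end{gather*}
With \eqref{small}, this gives
\begin{equation}\label{oubounds}
\begin{gathered}
\|\omega(v+F_1)\|_{L^2L^{1+}}+\|\omega F_2\|_{L^1L^{1+}}\les R^{1/2}e\,y,\\
\|\omega u\otimes E\|_{L^2L^{1+}}+\|\omega E\|_{L^\infty L^{1+}}+R^{1/2}\|\omega E\|_{L^2L^{1+}}\les e .
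\end{gathered}
\end{equation}
Put $G'=\Pi^*G$, so that $\la\nabla\ra G'$ is a bounded multiple of an atom. Let $\mu=R^{2/3}$ and $G''=S_\mu C_{\le\mu}G'$. By \eqref{Vfacts} and Sobolev's inequality, on $I$,
\begin{gather*}
\|G'-G''\|_{L^2L^{\infty-}}\les\mu^{-1/2},\\
\|(G'',\nabla G'',\mu^{-1}\partial_tG'')\|_{L^2L^{\infty-}}+\|G''\|_{L^\infty L^{\infty-}}\les1 .
\end{gather*}
By \eqref{small}, the pairing of $\chi^-\omega u^\perp$ with $G'-G''$ is $\les R^{1/6}e\le e^{1/2}$. In the pairing with $G''$ we insert \eqref{ou} and integrate by parts. By \eqref{oubounds}, the result, including the terms at the ends of $I$, is $\les R^{1/6}e+R^{1/2}e\,y$. This proves \eqref{claim}.

\textbf{Step 6: conclusion.} We have $\chi_0Z=\chi_0Y$, and
\[
\|\chi_0Y\|_{\cV(J)}\lesssim\|Y\|_{\cV(J)}+R^{-1}\|Y\|_{L^1H^1}\les e^{1/2}.
\]
To see the first inequality, note that $e^{it\Lambda}\chi_0e^{-it\Lambda}:H^1\to L^2$ has derivative $O(R^{-1})$. In each interval of a partition, insert a time at which $\|Y\|_{H^1}$ is at most its mean over that interval. This proves (1).

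By \eqref{small}, the terms $F-F^\sharp$ and the terms of type (C) have $L^1L^1$ norm $\les Re^{3/2}+e$ on $J\times B(0,10R)$. Here we use $\|Y\|_{L^3L^3}^3\le\|Y\|_{L^2L^2}\|Y\|_{L^4L^4}^2$ and $|v^\sharp|\lesssim R^{-1}$. For $\omega u$ we use \eqref{ou} and \eqref{oubounds}, which give the factor $Re^{3/2}+R^{1/2}e$. All these are $\lesssim R^{3/4}e$. The bound for $F^\sharp$ was shown in Step 4. This proves (2). \qed

\section{Proof of Proposition \ref{dyadic}}
We call a term \emph{acceptable} if it is bounded by a fixed negative power of $\lambda$. For $T\le N^{1/\delta_1^2}$, any negative power of $N$ is acceptable. By Lemma \ref{test}(4), if $\tilde z$ is bounded in $H^1$, then
\begin{equation}\label{deriv}
\frac d{dt}\la\tilde z,\phi\ra=\la(\partial_t+i\Lambda+B\cdot\nabla)\tilde z,\phi\ra+O(\lambda^{-1/6}T^{-1}).
\end{equation}

\subsection{The range $T\le N^{5/2}$}
Let $\vartheta$ be a real function with $\nabla\vartheta$ bounded in $W^{2,\infty}$, and put $\tilde z=e^{i\vartheta}z$. By \eqref{zeq},
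\begin{equation}\label{gauge}
(\partial_t+i\Lambda)\tilde z=-(A-\nabla\vartheta)\cdot\nabla\tilde z+i(\partial_t\vartheta)\tilde z+\tilde{\mathcal R},
\end{equation}
where
\[
\tilde{\mathcal R}=e^{i\vartheta}\mathcal R+\big(\tfrac12\Delta\vartheta+iA\cdot\nabla\vartheta-\tfrac i2|\nabla\vartheta|^2\big)\tilde z+i[\Lambda_1,e^{i\vartheta}]z .
\]
From \eqref{pair} we obtain
\begin{equation}\label{gaugeerr}
|\la\tilde{\mathcal R},\phi\ra|\lesssim X^{-1}(1+\|\nabla\vartheta\|_{H^2}),\qquad |\la\tilde z-z,\phi\ra|\lesssim X^{-1}\|\vartheta\|_{H^1}.
\end{equation}
Put $k=1/L$ if $T\le N^{1/4}$, and $k=N^{-1+\delta_1}$ otherwise. Let
\[
a_0=S_ka,\qquad \vartheta_1=\Delta^{-1}\dv(a-a_0).
\]
Then $\nabla\vartheta_1=a-a_0$, and $\|\vartheta_1\|_{H^1}+\|\partial_t\vartheta_1\|_{H^1}\lesssim k^{-1}\le N^{1-\delta_1}$. Take $\vartheta=\vartheta_1$. For all $T\le N^{1/\delta_1^2}$, the errors \eqref{gaugeerr} and the term $\partial_t\vartheta_1$ make acceptable contributions. So does $v^\flat\cdot\nabla\tilde z$, by Lemma \ref{test}(5).

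\textbf{Case 1: $T\le N^{1/4}$.} Here $A-\nabla\vartheta_1=B+v^\flat$, so \eqref{deriv} finishes the proof.

\textbf{Case 2: $N^{1/4}<T\le N^{5/2}$.} The term $-a_0\cdot\nabla\tilde z$ remains. Let $\chi$ be a cutoff to a large fixed disc. Put $\varsigma=T^{-2/3}$ and $q=\chi(x/Nt)\,x\cdot a_0$, and define
\[
\vartheta_2=\int_0^\varsigma\Big(1-\frac s\varsigma\Big)q(e^{-s}t,e^{-s}x)\,ds,\qquad \tilde q=\frac1\varsigma\int_0^\varsigma q(e^{-s}t,e^{-s}x)\,ds .
\]
Then $(t\partial_t+x\cdot\nabla)\vartheta_2=q-\tilde q$. Moreover
\[
\|\nabla^j\vartheta_2\|_{L^2}\lesssim\varsigma Xk^j,\qquad \|\nabla^j\vartheta_2\|_{L^\infty}\lesssim\varsigma Xk^{j+1},\qquad \varsigma X\le N^{11/6}.
\]
So we may take $\vartheta=\vartheta_1+\vartheta_2$, and the errors \eqref{gaugeerr} are still acceptable. Where $\phi$ is not negligible, the remaining terms are
\[
(\nabla\vartheta_2-a_0)\cdot\nabla\tilde z+i(\partial_t\vartheta_2)\tilde z=(\nabla\vartheta_2-a_0)\cdot\Big(\nabla-\frac{ix}t\Big)\tilde z-\frac it\tilde q\,\tilde z .
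\]
In the first term on the right we integrate by parts. The function $(\nabla-ix/t)\phi$ is the wave with amplitude $i(\xi-V)b+\nabla b/t$, so it satisfies \eqref{pair}. This term therefore contributes $O(N^{-1}(1+\varsigma Xk))$, which is acceptable.

For the second term we use \eqref{pair} and $\|\nabla\tilde q\|_{L^2}\lesssim Xk$. It remains to show that the time average of $X^{-1}\|\tilde q\|_{L^2}$ is acceptable. Let $f=S_k(\QQ(\rho u)-i\nabla\Phi)$. The momentum equation has the form
\[
\partial_t(\rho u)+\nabla\Phi=(c^2-\tfrac14\Delta)\Delta\nabla\Phi+\dv O_{L^1}(1).
\]
By Bernstein's inequality and \eqref{current}, $\|(\partial_t+i)f\|_{L^2}\lesssim k^2$ and $\|a_0-\re f\|_{L^2}\lesssim k$. Hence, near an interval $I$ of length $T^{3/4}$,
\[
a_0=\re(e^{-it}f_I(x))+O_{L^2}(N^{-1/10}),\qquad \|f_I\|_{L^2}\lesssim1 .
\]
Plancherel's theorem in $t$, with dual variable $e^{-s}$, gives
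\[
\iint\Big|\frac1\varsigma\int_0^\varsigma e^{-s}e^{-ite^{-s}}f_I(e^{-s}x)\,ds\Big|^2dt\,dx\lesssim\varsigma^{-1}=T^{-1/12}|I| .
\]
So the time average in question is $O(N^{-1/10}+T^{-1/24})$. This completes Case 2.

\subsection{Boxes and an oscillatory integral}
From now on $T>N^{5/2}$. Then $L\le T^{14/15}$ and $\varrho=\lambda^{-\delta_1}L/T$.

Cut $[T,2T]$ into intervals $J$ with $L/2\le|J|\le L$. Consider the boxes $Q=J\times B(x_Q,L)$, $x_Q\in L\mathbb Z^2$, and let $t_Q=\min J$. Let $\chi_Q$ be a subordinate partition of unity in $x$, and let $\tilde\chi_Q$ be a cutoff equal to $1$ on $B(x_Q,2L)$. Up to negligible errors, we need only the boxes for which $J\times B(x_Q,2L)$ meets $\cG$. Put
\[
e_Q=\lambda^{-5}+|J|^{-1}\int_J\cE_L(t,x_Q)\,dt .
\]
By Lemma \ref{test}(2) and \eqref{dens},
\begin{equation}\label{eQ}
e_Q\lesssim\lambda^{\delta_1}L/X\le L^{-\frac12-\delta_2},\qquad \sum_Qe_Q\les T/L .
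\end{equation}
So Proposition \ref{box} applies to each $Q$.

The quadratic terms that we still have to treat are bounded in $L^\infty L^1$. By Lemma \ref{test}(3), in these terms we may freeze $b$ at $t_Q$, with an acceptable error. By \eqref{disp}, we may then cut it off, smoothly at scale $L/T$, to the rays that pass within $O(L)$ of $x_Q$ during $J$. We call the resulting amplitude $b_Q$, and the corresponding free wave $\phi_Q$. The support of $b_Q$ lies in a rectangle about $\xi_Q=V^{-1}(x_Q/t_Q)$, with radial side $O(NL/T)$ and transverse side $O(L/T)$.

Define the resonance functions
\[
\Omega_\pm(\xi_1,\eta)=\Lambda(\xi_1\pm\eta)-\Lambda(\xi_1)\mp\Lambda(\eta).
\]
Fix $\gamma\in C_c^\infty(-1,1)$ whose Fourier transform does not vanish on $[-1,1]$. For $f_1,f_2\in\cV(J)$ and $L^{-1}\le\mu\le1$, we have
\begin{equation}\label{reduce}
\Big|\int_J\int f_1f_2^\pm\bar\phi_Q\Big|\les\Big(\sup_{|\tau|\le2\mu}\|\mathcal T_\tau\|+\frac1T\Big(\frac L\mu\Big)^{1/2}\Big)\|f_1\|_\cV\|f_2\|_\cV .
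\end{equation}
Here $\mathcal T_\tau$ is the operator on $L^2$ with kernel
\[
L\gamma(L(\Omega_\pm+\tau))\,e^{it_Q\Omega_\pm}\,\overline{b_Q(\xi_1\pm\eta)},
\]
where $\eta$ is restricted to the frequencies of $f_2$. To prove \eqref{reduce}, divide $f_1$ by $\hat\gamma((t-t_Q)/L)$ and insert this factor in the integral. Then use \eqref{Vfacts} for the terms with $C_{>\mu}$, and \eqref{super} for the remaining term.

The norm of $\mathcal T_\tau$ is governed by the rotational curvature (see \cite[Chapter XI]{Stein}). For a function $\Omega(x,y)$ on $\R^2\times\R^2$ it is
\[
\mathsf J=\nabla_x^\perp\Omega\cdot(\nabla^2_{xy}\Omega)\nabla_y^\perp\Omega .
\]

\begin{lemma}\label{osc}
Let $\lambda^{\delta_1}\le K\le T/L$, $0<\kappa\le1$ and $0<r\le\min(\kappa,L/T)$. Let $\mathcal U\subset B(0,K)$ be open, and let $\mathcal B$ be a disc of radius at most $\kappa K^{-10}$. Let $\Omega$ be real, with all derivatives of positive order $O(K)$ on $\mathcal U\times\mathcal B$. For each $y\in\mathcal B$, let $b(\cdot,y)\in C_c^\infty(\mathcal U)$ satisfy $|\partial_x^\beta b|\lesssim r^{-|\beta|}$.

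Suppose that each set $\{x\in\supp b(\cdot,y):|\Omega(x,y)|\le1/L\}$ has measure at most $Kr/L$, and that on these sets
\[
|\nabla_x\Omega|\ge K^{-1},\qquad|\nabla_y\Omega|\ge K^{-1},\qquad|\mathsf J|\ge\kappa .
\]
Then for $t\sim T$ the operator $\mathcal T$ with kernel $L\gamma(L\Omega)e^{it\Omega}b$ has norm $\lesssim K^C(T\kappa)^{-1/2}$.
\end{lemma}
\begin{proof}
The kernel of $\mathcal T^*\mathcal T$ at $(y,y')$ is an integral in $x$ with phase $t\Psi$, where $\Psi=\Omega(\cdot,y')-\Omega(\cdot,y)$. Let $d=|y-y'|$ and $d_0=K^6/(T\kappa r)\ge K^6/(L\kappa)$.

Suppose that $d\ge d_0$. On the support of the integrand $|\Psi|\le2/L$. So the component of $y'-y$ along $\nabla_y\Omega$ is $O(K/L+K^2d^2)$. The vector field $\mathsf D=\nabla_x^\perp\Omega(\cdot,y)\cdot\nabla_x$ is divergence free and annihilates $\Omega(\cdot,y)$. By Taylor's formula,
\[
|\mathsf D\Psi|\ge\frac{\kappa d}{CK}-C\Big(\frac{K^3}L+K^4d^2\Big)\gtrsim\frac{\kappa d}K,\qquad |\mathsf D^j\Psi|\lesssim K^{j+1}d .
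\]
We integrate by parts with $(t\mathsf D\Psi)^{-1}\mathsf D$. On $\gamma(L\Omega(\cdot,y'))$ this gains $L/T$. On the other factors it gains $K^4/(T\kappa dr)$. Each step therefore gains $K^{-1}$, and this part of the kernel is negligible.

For fixed $x$, the set of $y'$ with $d\le d_0$ and $|\Omega(x,y')|\le1/L$ has measure $O(Kd_0/L)$. Schur's test now gives $\|\mathcal T\|^2\lesssim L^2\cdot\frac{Kr}L\cdot\frac{Kd_0}L=K^8(T\kappa)^{-1}$.
\end{proof}

\subsection{The range $N^{5/2}<T\le N^{1/\delta_1^2}$}
We use \eqref{gauge} with $\vartheta=\vartheta_1$. Only $\int\la a_0\cdot\nabla\tilde z,\phi\ra\,dt$ remains.

Proposition \ref{box} and Bernstein's inequality give $|a_0|\les kL^{-1/4}$ on $\cG$. Also $\|\nabla(\tilde z-z)\|_{L^1}\lesssim k^{-1}$. So we may replace $\tilde z$ by $z$. It then suffices to sum \eqref{reduce} over $Q$, where $f_1$ is the part of $\nabla(\chi_Qz)$ at frequencies $\sim N$, and $f_2=S_k(\tilde\chi_Qz')$. By Proposition \ref{box}, $\|f_1\|_\cV\|f_2\|_\cV\les Ne_Q$. We take $\mu=\frac1{10}$.

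The substitution $\xi_1=Nx$, $\eta=y/N$ does not change $\|\mathcal T_\tau\|$. For $|x|\sim1$ and $|y|\le N^{\delta_1}$, \eqref{Lam} gives
\[
\Omega_\pm=\pm(x\cdot y-1)+O(N^{-1}),
\]
and the error has the same bound for all its derivatives. Where $|\Omega_\pm+\tau|\le1/L$, we have $x\cdot y\sim1$. There $|\mathsf J|\sim1$, and the radial derivative of $\Omega_\pm$ in $x$ has size $1$. The rescaled rectangle has width $O(L/X)$, so the sets in Lemma \ref{osc} have measure $O(1/X)$.

We cover the range of $y$ by $\lambda^{C\delta_1}$ small discs, and apply Lemma \ref{osc} with $\kappa\sim1$, $r=\varrho/N$ and $K=\lambda^{2\delta_1}$. This gives $\|\mathcal T_\tau\|\lesssim\lambda^{C\delta_1}T^{-1/2}$. By \eqref{eQ}, the total is at most
\[
\lambda^{C\delta_1}NT^{1/2}L^{-1}\lesssim\lambda^{C\delta_2}N^{1/3}T^{-1/6}\le\lambda^{C\delta_2}T^{-1/30}.
\]
This is acceptable.

\subsection{The range $T>N^{1/\delta_1^2}$}
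Powers of $N$ are now harmless. We use \eqref{deriv} with $\tilde z=z$, together with \eqref{Zeq}.

Apply Proposition \ref{box}(2) with $G=\chi_Q\overline{M_0^*\phi}$. The terms of type (C), the term $p$, and the terms $F-F^\sharp$ of type (V) contribute
\[
\les\sum_QL^{3/4}e_QN^2T^{-1}\les N^2L^{-1/4}.
\]
By \eqref{zeta} and \eqref{sigma}, the terms $F^\sharp$ add up, at frequency $N$, to
\[
-v^\sharp\cdot\nabla w_2+i\Lambda(-\Delta)^{-1}(v^\sharp\cdot\nabla\sigma).
\]
This is $-B\cdot\nabla z$, up to a commutator of size $O(1/L)$ in $L^1_x$. So it cancels in \eqref{deriv}.

Only the terms of type (Q) are left. Put $K=T^{\delta_1}$. If an input has frequency $\gtrsim K$ and the output has frequency $N$, then $\beta=0$, and the contribution is $O(K^{-1})$. It remains to sum over $Q$ the integrals $\int_J\int f_1^\pm f_2^\pm\bar\phi_Q$. Here $f_1$ and $f_2$ are obtained from $\chi_QZ$ and $\tilde\chi_QZ$ by smooth multipliers supported in $|\xi|\le K$, and we have absorbed the symbol of $M_0$ in $b_Q$. By Proposition \ref{box}, $\|f_i\|_\cV\les Ke_Q^{1/2}$.

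We take $\mu=T^{-1/2}$. The last term in \eqref{reduce} then contributes $\les K^2(L\mu)^{-1/2}$ in total, which is acceptable. If both factors are conjugated there is no resonance, and this is the only contribution. So we may assume that $f_1$ is not conjugated.

\begin{lemma}\label{fold}
Let $\xi=\xi_1\pm\eta$, with $|\xi|\sim N$ and $|\xi_1|,|\eta|\lesssim K$. Let $|\Omega_\pm|$ be smaller than a suitable constant. Then $|\nabla_{\xi_1}\Omega_\pm|\gtrsim K^{-1}$ and $|\nabla_\eta\Omega_\pm|\gtrsim K^{-1}$. Moreover:

$\mathrm{(1)}$ For $\Omega_+$ we have $|\mathsf J|\gtrsim1$.

$\mathrm{(2)}$ There are two points $\eta^1(\xi),\eta^2(\xi)$, with $|\eta^i|\sim1$, $\xi\cdot\eta^i=O(1)$ and $|\nabla_\xi\eta^i|\lesssim N^{-1}$, such that for $\Omega_-$,
\[
|\Omega_-|+|\mathsf J|\gtrsim\min\big(1,|\eta-\eta^1(\xi)|,|\eta-\eta^2(\xi)|\big).
\]
\end{lemma}
\begin{proof}
Since $|\Lambda(\xi)-\Lambda(\xi_1)|\ge\frac12$, we have $|\nabla_{\xi_1}\Omega_\pm|\sim|\eta|\gtrsim K^{-1}$. The function $\Omega_+$ is symmetric, so for it we also get the other gradient bound, and we may assume $|\eta|\le|\xi_1|$. In both cases $|\xi_1|\gtrsim N$.

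Let $r=|\eta|$, and regard $\Lambda$ as a function of $r$. By \eqref{Lam},
\[
\Omega_\pm=\pm(\xi\cdot\eta-\Lambda(r))-\tfrac12r^2+O(N^{-2}).
\]
For $\Omega_-$ this gives $\xi\cdot\eta=O(1)$, and so $|\nabla_\eta\Omega_-|\sim|\xi-\eta|\gtrsim N$. Using also $\nabla^2\Lambda(\xi)=I+O(N^{-4})$, we find
\[
\mathsf J=\Omega_\pm+H_\pm(r)+\text{error},\qquad H_\pm=\tfrac12r^2\pm(\Lambda-r\Lambda').
\]
The error is $O(N^{-2})$ for $\Omega_+$, where $r\lesssim N$. It is $O(N^{-2}\la r\ra^2)$ for $\Omega_-$.

Since $\Lambda-\frac12r^2\ge\min(1,c^2)$, we have
\[
H_+=\Lambda^{-1}\big(1+\tfrac12r^2(\Lambda-\tfrac12r^2)\big)\gtrsim1 .
\]
This proves (1). Next, $H_-(0)=-1$ and $H_-'=r(1+\Lambda'')\sim r$. So $H_-$ has one simple zero $r_0$ and grows like $r^2$. Near $r=r_0$ we use $(r,\xi\cdot\eta)$ as coordinates for $\eta$, on each side of the line $\R\xi$. The errors above are $O(N^{-2})$ in $C^1$, as functions of these coordinates and of $|\xi|$. The inverse function theorem, applied to $(\Omega_-,\mathsf J)$, gives (2).
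\end{proof}

Put $\kappa=T^{-1/3+4\delta_2}$. In the case of $\Omega_-$, let $P^i$ be a smooth projection which equals $1$ within distance $\kappa$ of $\eta^i(\xi_Q)$ and vanishes beyond distance $2\kappa$. We first replace $f_2$ by $(1-P^1-P^2)f_2$.

Now $\kappa$ is much larger than $\mu$ and $NL/T$. So in both cases Lemma \ref{fold} gives $|\mathsf J|\gtrsim\kappa$ on the support of the kernel of $\mathcal T_\tau$. Cut the range of $\eta$ into pieces of diameter $NL/T$. The corresponding values of $\xi_1$ lie in discs of comparable size with bounded overlap. On each piece we apply Lemma \ref{osc}, with $r=\varrho$ and with $K^2$ in place of $K$. This gives $\|\mathcal T_\tau\|\lesssim K^C(T\kappa)^{-1/2}$. By \eqref{eQ} the total is at most
\[
K^C(T\kappa)^{-1/2}\,T/L\le T^{C\delta_1-\delta_2},
\]
which is acceptable.

\subsection{The contribution of the fold}
It remains to treat $P^if_2$, for a fixed $i$. Put
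\[
\eta_Q=\eta^i(\xi_Q),\qquad \xi_Q'=\xi_Q+\eta_Q,\qquad V'=V(\xi_Q'),\qquad V''=V(\eta_Q).
\]
The frequency of $f_1$ is now close to $\xi_Q'$, so only the component $z$ of $Z$ occurs in it. The integral over $Q$ is therefore $T^{-1}\int\la z,F_Q\ra\,dt$, where
\[
F_Q=1_J\,T\chi_Q\,m(D)(\phi_QP^if_2)
\]
and $m$ is a smooth multiplier. We must show that $\sum_Q|\int\la z,F_Q\ra\,dt|$ is smaller than $T$ by a power of $T$. We omit negligible errors.

\textbf{Step 1: a second test wave.} Let $G$ solve $(\partial_t+i\Lambda)G=F_Q$, with $G=0$ after $J$. We consider it on $J^*=[t_Q-L_1,t_Q]\cup J$. Its frequencies lie within $O(\kappa)$ of $\xi_Q'$. Since $\kappa L_1\ll L$, it is supported in
\[
B_Q(t)=B\big(x_Q+(t-t_Q)V',\,CNL\big).
\]
Also
\begin{equation}\label{GL2}
\|F_Q\|_{L^\infty L^2}\le T^{C\delta_1}e_Q^{1/2},\qquad \|G\|_{L^\infty L^2}\le T^{C\delta_1}Le_Q^{1/2}.
\end{equation}

We have $\kappa^2L_1\le T^{C\delta_3}$. So for $|t|\lesssim L_1$, the kernel of $e^{-it\Lambda}$ on a $\kappa$-neighbourhood of a point $\xi$ is bounded by $T^{C\delta_3}\kappa^2\la\kappa(x-tV(\xi))\ra^{-10}$. Apply this to $P^if_2$, using \eqref{super} with $\mu$ a large power of $T$. We get
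\begin{equation}\label{Fmaj}
|F_Q(t,x)|\le T^{C\delta_3}\mathsf f(x-tV''),\qquad \|\mathsf f\|_{L^2}\le e_Q^{1/2},
\end{equation}
where $\mathsf f(x)\lesssim\la\kappa(x-x')\ra^{10}\mathsf f(x')$.

Let $\mathsf n$ be a unit vector orthogonal to $V'-V''$, and put $\nu=(x-tV')\cdot\mathsf n$. Let $\mathsf g(\nu)$ be the $L^2$ norm of $\mathsf f$ on the line $x\cdot\mathsf n=\nu$. Note that $|V'-V''|\ge1$. Duhamel's formula and the Cauchy--Schwarz inequality in time give
\begin{equation}\label{Gmaj}
|G|\le T^{C\delta_3}L^{1/2}\mathsf g(\nu),\qquad\|\mathsf g\|_{L^2}\le e_Q^{1/2},\qquad \|G\|_{W^{1,\infty}_{t,x}}\le T^{C\delta_3}L^{1/4}e_Q^{1/2}.
\end{equation}
For the last bound we used $\|\mathsf g\|_{L^\infty}\lesssim(\kappa e_Q)^{1/2}$ and the equation for $G$.

\textbf{Step 2: deleting rays.} Put $e_Q^*=\lambda^{-4}+L_1^{-1}\int_{J^*}\cE_{L_1}(t,x_Q)\,dt$. By Lemma \ref{test}(2) and \eqref{dens},
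\[
e_Q\le T^{C\delta_3}e_Q^*,\qquad e_Q^*\le T^{-\frac13+C\delta_3},\qquad \sum_QLe_Q^*\le T^{1+C\delta_3}.
\]
Since $\delta_3\ll\delta_4$, we may ignore any contribution of $Q$ which is at most
\begin{equation}\label{goal}
T^{C\delta_3-\delta_4/4}\,Le_Q^* .
\end{equation}

Let $L_2=T^{-\delta_4}L$. Cover $J^*\times B(x_Q,CNL_1)$ by boxes $Q'$ of size $L_2$, and define $e_{Q'}$ like $e_Q$, at scale $L_2$. Then $\sum e_{Q'}\le T^{\delta_4+C\delta_3}e_Q^*$. Call $Q'$ \emph{heavy} if $e_{Q'}>L_2^{-1/2-\delta_3}$. There are at most $T^{\delta_4/2+C\delta_3}$ heavy boxes, and Proposition \ref{box} applies to all the others.

Choose a cutoff $\chi_*(x-tV')$, smooth at scale $L_2$, which vanishes within distance $L_2$ of every heavy box. We can arrange that $\chi_*=1$ outside $T^{\delta_4/2+C\delta_3}$ discs of radius $CNL_2$. Let $\varphi(t)$ increase smoothly from $0$ to $1$ on $[t_Q-L_1,t_Q]$. Put $\tilde G=\varphi\chi_*G$. Integrating $\frac d{dt}\la z,\tilde G\ra$ over $J^*$, we obtain
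\begin{equation}\label{four}
\begin{split}
\int\la z,F_Q\ra={}&\int\la z,(1-\chi_*)F_Q\ra-\int\varphi\la z,[\partial_t+i\Lambda,\chi_*]G\ra\\
&-\int\la(\partial_t+i\Lambda)z,\tilde G\ra-\int\varphi'\la z,\chi_*G\ra .
\end{split}
\end{equation}

A point that moves with velocity $V''$ spends a time $O(NL_2)$ in each deleted tube. By \eqref{Fmaj},
\[
\|(1-\chi_*)F_Q\|_{L^2L^2}^2\le T^{C\delta_3-\delta_4/2}Le_Q .
\]
So the first term in \eqref{four} is bounded by \eqref{goal}. The frequencies of $G$ are within $O(\kappa)$ of $\xi_Q'$, and $\chi_*$ moves with velocity $V'$. Hence the commutator has $L^2$ norm $O(\kappa L_2^{-1}\|G\|_{L^2})$. The second term is therefore at most $T^{C\delta_4}\kappa Le_Q^*$, which is smaller than \eqref{goal}.

\textbf{Step 3: the third term.} Insert \eqref{Zeq}, and move the operators in $\cM$ onto $\tilde G$. This preserves \eqref{GL2} and \eqref{Gmaj}, and only boxes which are not heavy contribute. By Proposition \ref{box}(2), all terms other than those of type (Q) contribute at most
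\begin{equation}\label{better}
T^{C\delta_4}L\,(e_Q^*)^{3/2}.
\end{equation}
This is smaller than \eqref{goal}.

Consider a term of type (Q). Put $K'=T^{\delta_4}$ and $s=(K')^{-3}$. By \eqref{Gmaj}, $|\tilde G|\le T^{C\delta_3}$. So the inputs with frequency $\gtrsim K'$ contribute at most $T^{C\delta_3}(K')^{-1}Le_Q^*$.

On each box $Q'$, what remains has the form $\iint Y_1^\pm Y_2^\pm\bar G'$. Here $G'$ is $M_0^*\tilde G$ times a spatial cutoff. The $Y_j$ have frequencies at most $K'$, and $\|Y_j\|_\cV\les K'e_{Q'}^{1/2}$. We have
\[
\|C_{>s}G'\|_{L^2L^2}\lesssim s^{-1}\|(\partial_t+i\Lambda)G'\|_{L^2L^2}\le T^{C\delta_4}(Le_Q)^{1/2}.
\]
Using this, \eqref{Vfacts} and \eqref{Gmaj}, we may insert or remove $C_{\le s}$ on any of the three factors. The errors add up to at most \eqref{better}.

Call a frequency $\zeta$ \emph{transverse} if $|(V(\zeta)-V')\cdot\mathsf n|\ge s$. A free wave with transverse frequencies and unit $L^2$ norm has norm $O(s^{-1/2})$ in $L^2$ of each plane $\{\nu=\text{const}\}$. This follows from Plancherel's theorem and the convexity of $\Lambda$. By \eqref{super} and \eqref{Gmaj}, the transverse part of $Y_1$ contributes
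\[
\les s^{-1/2}\|Y_1\|_\cV\,\|Y_2\|_{L^2L^2}\,T^{C\delta_3}L^{1/2}\|\mathsf g\|_{L^2}.
\]
The sum over $Q'$ is at most \eqref{better}. The same holds for $Y_2$.

We claim that two frequencies $\zeta_1,\zeta_2$ which are not transverse do not contribute, once $C_{\le s}$ has been inserted on all three factors. Otherwise $\zeta_3=\pm\zeta_1\pm\zeta_2$ equals $\xi_Q'+O(\kappa)$, and after relabelling the three frequencies satisfy the hypothesis of Lemma \ref{det}. The three velocities $V(\zeta_j)$ lie within $O(s)$ of the line through $V'$ and $V''$. Hence $\mathfrak d=O(sK')$, and the lemma gives $\zeta_j\wedge\zeta_3=O(sK')$.

It follows that $V(\zeta_1)$ and $V(\zeta_2)$ also lie within $O(sK')$ of the line $\R V'$. By Lemma \ref{fold}(2), the two lines meet at $V'$ at an angle $\gtrsim N^{-1}$. Therefore $\zeta_1$ and $\zeta_2$ both equal $\xi_Q'+O(NsK')$. This contradicts $\pm\zeta_1\pm\zeta_2=\xi_Q'+O(\kappa)$, and proves the claim.

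\textbf{Step 4: the fourth term.} Let $P_Q$ be the projection onto the squares of the lattice $\kappa\mathbb Z^2$ which lie within $O(\kappa)$ of $\xi_Q'$. We claim that, for each $t$,
\begin{equation}\label{bessel}
\sum_{Q:\,t\in J^*}\|P_Qz(t)\|_{L^2(B_Q(t))}^2\le T^{C\delta_2}.
\end{equation}
Fix a lattice square and a point $x$. We count the boxes $Q$ such that $P_Q$ contains this square and $x\in B_Q(t)$. The map $\xi\mapsto\xi+\eta^i(\xi)$ is bi-Lipschitz, so the square determines $\xi_Q$ and $V'$ up to $O(\kappa)$. The condition $x\in B_Q(t)$ says that
\[
t_Q\big(V(\xi_Q)-V'\big)=x-tV'+O(NL),\qquad\text{where } |V(\xi_Q)-V'|\sim1 .
\]
So $t_Q$ and $x_Q$ are determined up to $O(N\kappa T)$. This leaves $O((N\kappa T/L)^3)\le T^{C\delta_2}$ boxes, and \eqref{bessel} follows from Plancherel's theorem.

By \eqref{GL2}, \eqref{bessel}, \eqref{eQ} and the Cauchy--Schwarz inequality, the sum over $Q$ of the fourth terms in \eqref{four} is at most
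\[
T^{C\delta_2}\frac L{L_1}\Big(L_1\sum_Qe_Q\Big)^{1/2}T^{1/2}\le T^{1+C\delta_2-\delta_3/2}.
\]
Since $\delta_2\ll\delta_3$, this gains a power of $T$. The proof of Proposition \ref{dyadic}, and with it that of Theorem \ref{main}, is complete. \qed

\begin{thebibliography}{99}

\bibitem{AM1} P. Antonelli and P. Marcati, \emph{On the finite energy weak solutions to a system in quantum fluid dynamics}, Comm. Math. Phys. 287 (2009), 657--686.

\bibitem{AM2} P. Antonelli and P. Marcati, \emph{The quantum hydrodynamics system in two space dimensions}, Arch. Ration. Mech. Anal. 203 (2012), 499--527.

\bibitem{AMZ} P. Antonelli, P. Marcati and H. Zheng, \emph{An intrinsically hydrodynamic approach to multidimensional QHD systems}, arXiv:1912.05448.

\bibitem{Aud} C. Audiard, \emph{On the time of existence of solutions of the Euler--Korteweg system}, arXiv:1906.01385.

\bibitem{AH} C. Audiard and B. Haspot, \emph{Global well-posedness of the Euler--Korteweg system for small irrotational data}, Comm. Math. Phys. 351 (2017), 201--247.

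\bibitem{BKM} J. T. Beale, T. Kato and A. Majda, \emph{Remarks on the breakdown of smooth solutions for the 3-D Euler equations}, Comm. Math. Phys. 94 (1984), 61--66.

\bibitem{BHHT} I. Bejenaru, S. Herr, J. Holmer and D. Tataru, \emph{On the 2D Zakharov system with $L^2$ Schr\"odinger data}, Nonlinearity 22 (2009), 1063--1089.

\bibitem{BHT} I. Bejenaru, S. Herr and D. Tataru, \emph{A convolution estimate for two-dimensional hypersurfaces}, Rev. Mat. Iberoam. 26 (2010), 707--728.

\bibitem{BCW} J. Bennett, A. Carbery and J. Wright, \emph{A non-linear generalisation of the Loomis--Whitney inequality and applications}, Math. Res. Lett. 12 (2005), 443--457.

\bibitem{BDD} S. Benzoni-Gavage, R. Danchin and S. Descombes, \emph{On the well-posedness for the Euler--Korteweg model in several space dimensions}, Indiana Univ. Math. J. 56 (2007), 1499--1579.

\bibitem{Guo} Y. Guo, \emph{Smooth irrotational flows in the large to the Euler--Poisson system in $\R^{3+1}$}, Comm. Math. Phys. 195 (1998), 249--265.

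\bibitem{GNT} S. Gustafson, K. Nakanishi and T.-P. Tsai, \emph{Scattering for the Gross--Pitaevskii equation}, Math. Res. Lett. 13 (2006), 273--285.

\bibitem{Haas} F. Haas, \emph{Quantum Plasmas: An Hydrodynamic Approach}, Springer, New York, 2011.

\bibitem{HHK} M. Hadac, S. Herr and H. Koch, \emph{Well-posedness and scattering for the KP-II equation in a critical space}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 26 (2009), 917--941.

\bibitem{IT} M. Ifrim and D. Tataru, \emph{Global bounds for the cubic nonlinear Schr\"odinger equation (NLS) in one space dimension}, Nonlinearity 28 (2015), 2661--2675.

\bibitem{IL} A. D. Ionescu and V. Lie, \emph{Long term regularity of the one-fluid Euler--Maxwell system in 3D with vorticity}, Adv. Math. 325 (2018), 719--769.

\bibitem{IP} A. D. Ionescu and B. Pausader, \emph{The Euler--Poisson system in 2D: global stability of the constant equilibrium solution}, Int. Math. Res. Not. (2013), 761--826.

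\bibitem{KS} S. Kinoshita and R. Schippa, \emph{Loomis--Whitney-type inequalities and low regularity well-posedness of the periodic Zakharov--Kuznetsov equation}, J. Funct. Anal. 280 (2021); arXiv:2003.02694.

\bibitem{KSt} H. Koch and S. Steinerberger, \emph{Convolution estimates for singular measures and some global nonlinear Brascamp--Lieb inequalities}, arXiv:1404.4536.

\bibitem{KT} H. Koch and N. Tzvetkov, \emph{On the local well-posedness of the Benjamin--Ono equation in $H^s(\R)$}, Int. Math. Res. Not. (2003), 1449--1464.

\bibitem{KTY} H. Kurabe, R. Takada and T. Yoshizawa, \emph{Lower bounds for the lifespan of solutions to the Euler--Korteweg equations}, arXiv:2609.21244.

\bibitem{LW} D. Li and Y. Wu, \emph{The Cauchy problem for the two dimensional Euler--Poisson system}, J. Eur. Math. Soc. 16 (2014), 2211--2266.

\bibitem{LM} H. Li and P. Marcati, \emph{Existence and asymptotic behavior of multi-dimensional quantum hydrodynamic model for semiconductors}, Comm. Math. Phys. 245 (2004), 215--247.

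\bibitem{NW} M. Nakamura and T. Wada, \emph{Global existence and uniqueness of solutions to the Maxwell--Schr\"odinger equations}, Comm. Math. Phys. 276 (2007), 315--339.

\bibitem{Oz} T. Ozawa, \emph{Long range scattering for nonlinear Schr\"odinger equations in one space dimension}, Comm. Math. Phys. 139 (1991), 479--493.

\bibitem{Stein} E. M. Stein, \emph{Harmonic Analysis}, Princeton University Press, 1993.

\bibitem{Sun} C. Sun, \emph{Large time existence of Euler--Korteweg equations and two-fluid Euler--Maxwell equations with vorticity}, arXiv:2008.08354.

\bibitem{Tao} T. Tao, \emph{A (concentration-)compact attractor for high-dimensional non-linear Schr\"odinger equations}, Dyn. Partial Differ. Equ. 4 (2007), 1--53.

\bibitem{Wang} Q. Wang, \emph{Rough solutions of the 3-D compressible Euler equations}, Ann. of Math. 195 (2022), 509--654.

\bibitem{Yud} V. I. Yudovich, \emph{Non-stationary flows of an ideal incompressible fluid}, Zh. Vychisl. Mat. Mat. Fiz. 3 (1963), 1032--1066.

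\bibitem{Zhang} H. Zhang, \emph{Low regularity solutions of two-dimensional compressible Euler equations with dynamic vorticity}, arXiv preprint, 2020.

\bibitem{Zheng} H. Zheng, \emph{Large-norm solutions and the relaxation-time limit for quantum hydrodynamics on the two-dimensional torus}, arXiv:2602.21804.

\end{thebibliography}

\end{document}
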